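\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm e}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\yy}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\title{A Nearly Uniform Exponential Saving\\ for Multicolour Ramsey Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the diagonal $r$-colour Ramsey number satisfies
\[
 R_r(k)\le r^{rk}\exp\!\left(-c\frac{k}{(\log\log 8r)^2}\right)
\]
for all $r,k\ge2$, where $c>0$ is an absolute constant. The best previous
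saving in the exponent, due to Yang and Mao, was of order $k/\log^2(2r)$.
The new ingredient is a correlation inequality for the multicolour book
algorithm, proved by dependent random choice. We also obtain the corresponding
bound for off-diagonal Ramsey numbers near the diagonal.
\end{abstract}

\section{Introduction}
The Ramsey number $R_r(k)$ is the smallest $n$ for which every colouring of the
edges of $K_n$ with $r$ colours has a monochromatic $K_k$. Erd\H{o}s and
Szekeres \cite{ES} showed that $R_r(k)\le r^{rk}$. This was improved by an
exponential factor for $r=2$ by Campos, Griffiths, Morris and Sahasrabudhe
\cite{CGMS}, and for every fixed $r$ by Balister, Bollob\'as, Campos, Griffiths,
Hurley, Morris, Sahasrabudhe and Tiba \cite{BBC}. When an upper bound is written
as $r^{rk}\e^{-\sigma}$, we call $\sigma$ its \emph{saving}. The saving in
\cite{BBC} has order $k/r^{12}$. For large $k$, the known lower bounds have the
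form $2^{\Theta(rk)}$; see \cite{CP}.

Several papers have since reduced the dependence on $r$. For $k$ at least a
suitable power of $r$, savings of order $k/(r^9\log^6(2r))$,
$k/(r^2\log^4(2r))$ and $k/(r\log^2(2r))$ were obtained, respectively, by Narang
and Tang \cite{NT}, by Yang and Mao in an early version of \cite{YM}, and by Jo
\cite{Jo}. The strongest bound we know of is in the revised version of
\cite{YM}: for all $r,k\ge3$,
\begin{equation}\label{eq:YM}
 R_r(k)\le\frac2{r!}\,\frac{(r(k-1))!}{((k-1)!)^r}
 \exp\!\left(-c\frac{k}{\log^2(2r)}\right).
\end{equation}

These proofs grow cliques in all $r$ colours from a common reservoir, and keep
for each clique a large set of common neighbours, called its page set. Each step
passes to a part of the reservoir on which $r$ codegree correlations are all at
least $-h$, for a small tolerance $h$. If no correlation exceeds $\lambda h$,
there is such a part of relative size $\exp(-O(r\log r\log^2\lambda))$. Larger
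correlations must instead be converted into a density increment. In
\cite{BBC,Jo,YM} this is done by intersecting a page set with the neighbourhood
of one vertex. That costs a factor of about $r$ in the page set, and is
worthwhile only when $\lambda$ is a power of $r$. This is the source of the
factor $\log^2(2r)$ in \eqref{eq:YM}.

We show that an increment is already available when $\lambda$ is a power of
$\log r$. Write
\[
 L_r=\log\log(8r),
\]
so that $L_r>1$ for every $r\ge2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all integers $r,k\ge2$,
\[
 R_r(k)\le r^{rk}\exp\!\left(-c\frac{k}{L_r^2}\right).
\]
\end{theorem}

The saving is larger than that of \eqref{eq:YM} by a factor of order
$\log^2(2r)/L_r^2$, and larger than that of \cite{Jo} by a factor of order
$r\log^2(2r)/L_r^2$. The gain is in the dependence on $r$; for two colours one
should use \cite{CGMS,GNNW}. The natural next goal is a saving $ck$ with $c$
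absolute, that is, a bound $(r-c)^{rk}$, and beyond it a saving of order $rk$.
We have not proved either. Theorem~\ref{thm:main} misses the first by the factor
$L_r^2$.

As in \cite{Jo}, we deduce the diagonal bound from an off-diagonal one. Let
$R(k_1,\ldots,k_r)$ be the smallest $n$ for which every $r$-colouring of $K_n$
has a $K_{k_i}$ of colour $i$ for some $i\in[r]$. For a positive integer vector
$\bb=(b_1,\ldots,b_r)$, write $\bb+\one=(b_1+1,\ldots,b_r+1)$ and
\[
 B=\sum_ib_i,\qquad M=\max_ib_i,\qquad
 \M(\bb)=\frac{B!}{\prod_ib_i!},\qquad
 \psi(\bb)=\frac{\bigl(2B-(r+1)M\bigr)_+}{r},
\]
where $(x)_+=\max\{x,0\}$.

\begin{theorem}\label{thm:offdiag}
There are absolute constants $c,C>0$ such that, for every $r\ge2$ and every
positive integer vector $\bb$ with $M\ge CrL_r^2\log(8r)$,
\[
 R(\bb+\one)\le\frac2{r!}\,\M(\bb)\exp\!\left(-c\frac{\psi(\bb)}{L_r^2}\right).
\]
\end{theorem}

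On the diagonal $\psi(\bb)\ge M/2$, so in this range \eqref{eq:YM} holds with
$L_r^2$ in place of $\log^2(2r)$ and with the same prefactor.

The increment is found as follows. We measure the density between the reservoir
and a page set by a high moment of the degrees, minimised over all probability
measures on the reservoir. This quantity cannot decrease when the reservoir
shrinks. Suppose that many pairs have large correlation in many colours at once.
Either this gives an increment directly, or it can be amplified to produce many
long tuples with unusually large common neighbourhoods. In the second case,
dependent random choice finds a subset of the reservoir on which the density
increases in many colours simultaneously. No page vertices are discarded in
either case.

The book algorithm, and the use of power series with nonnegative coefficients,
come from \cite{BBC}. The way we combine a series with its odd part comes from
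\cite{YM}; our series has geometrically spaced zeros, as in Newman's
approximation of $|x|$ \cite{Newman}. Induction on the page set is used in
\cite{Jo}; see also \cite{GNNW}. Sections~\ref{sec:prelim} and~\ref{sec:proof}
follow \cite{YM} in their use of the exact multinomial coefficient and of
colour-dependent targets. Our use of dependent random choice \cite{FS} is
modelled on the sifting arguments of Kelley and Meka \cite{KM} and of Kelley,
Lovett and Meka \cite{KLM}. The new results are Theorems~\ref{thm:corr}
and~\ref{thm:book}.

\section{Multinomials and regularisation}\label{sec:prelim}
Logarithms are natural, $\ee_i$ is the $i$th coordinate vector, and $N_i(v)$ is
the set of vertices joined to $v$ in colour $i$. A \emph{colour-$i$ book} $(T,P)$
consists of a colour-$i$ clique $T$, the \emph{spine}, and a \emph{page set}
$P\subseteq\bigcap_{v\in T}N_i(v)$. We use the standard estimates
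\begin{equation}\label{eq:entropy}
 (B+1)^{-r}\e^{H(\bb)}\le\M(\bb)\le\e^{H(\bb)},
 \qquad\text{where } H(\bb)=\sum_ib_i\log\frac B{b_i}.
\end{equation}
The induction starts from the following form of the Erd\H{o}s--Szekeres bound.

\begin{lemma}[\cite{YM}]\label{lem:base}
For every positive integer vector $\bb$, we have
$R(\bb+\one)\le\frac2{r!}\M(\bb)$.
\end{lemma}

\begin{proof}
Counting the edges at one vertex gives
$R(\bb+\one)\le\sum_iR(\bb-\ee_i+\one)-(r-2)$. We use induction on $B$. If
$b_i\ge2$, the $i$th term is at most $\frac2{r!}\M(\bb-\ee_i)$. If $b_i=1$, it
equals $1$, which is at most $\frac2{r!}\M(\bb-\ee_i)+1-\frac2r$ because
$\M(\bb-\ee_i)\ge(r-1)!$. Now sum, using $\sum_i\M(\bb-\ee_i)=\M(\bb)$.
\end{proof}

A book is useful because lowering one coordinate of $\bb$ many times reduces
$\M(\bb)$ faster than geometrically.

\begin{lemma}\label{lem:curv}
If $q_i=b_i/B\le2/3$ and $1\le n\le b_i$, then
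\[
 \frac{\M(\bb-n\ee_i)}{\M(\bb)}\le q_i^n\exp\!\left(-\frac{n(n-1)}{6b_i}\right).
\]
\end{lemma}

\begin{proof}
The ratio is $\prod_{a=0}^{n-1}(b_i-a)/(B-a)$, and
\[
 \frac{b_i-a}{B-a}=q_i\left(1-\frac{a(1-q_i)}{b_i(1-a/B)}\right)
 \le q_i\e^{-a/(3b_i)}.\qedhere
\]
\end{proof}

We also need to turn upper bounds on degrees into lower bounds. The next lemma
is a variant of the degree profile in \cite{YM}.

\begin{lemma}\label{lem:profile}
Let $(q_1,\ldots,q_r)$ be a probability vector and let $0<\eta\le1/2$. Suppose
that an $r$-coloured complete graph on a set $W$ has $|W|\ge4/\eta$ and
$|N_i(v)|\le\e^\eta q_i|W|$ for all $v$ and $i$. Then there are $X\subseteq W$ and
$z_1,\ldots,z_r\ge0$ such that
\[
 |X|\ge8^{-r}|W|,\qquad \sum_iz_i\le4\eta,\qquad
 |N_i(x)|\ge(q_i-z_i)|W|\quad(x\in X,\ i\in[r]).
\]
\end{lemma}

\begin{proof}
For each $v$, the numbers $\e^\eta q_i-|N_i(v)|/|W|$ are nonnegative and have sum
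$\e^\eta-1+1/|W|\le2\eta$. Round each up to a multiple of $2\eta/r$. The rounded
numbers sum to at most $4\eta$, so there are at most $\binom{3r}r\le8^r$ possible
rounded vectors. Let $(z_i)$ be the most frequent one, and let $X$ be the set of
vertices that give it.
\end{proof}

\section{The correlation lemma}\label{sec:corr}
In this section and the next, $\ell_0$ is a sufficiently large absolute constant.
The integers $r\ge2$ and $t$ and the real number $\ell$ satisfy
\begin{equation}\label{eq:params}
 \ell\ge\max\{\ell_0,\log r\},\qquad t\ge100\ell,\qquad rt\ge\ell^{30},
\end{equation}
and we put $s=\lceil t/\ell^{20}\rceil$. The powers of $\ell$ are not optimised,
and we freely use $\ell\ge\ell_0$ to absorb constants.

Let $X$ be a nonempty finite set with uniform probability measure $\mu$, and let
$I\subseteq[r]$. For each $i\in I$ we are given a finite probability space $Y_i$,
a function $\phi_i\colon X\times Y_i\to[0,\infty)$ and a number $h_i$. Norms and
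expectations over $y$ refer to the measure on $Y_i$. Writing
$\beta_i(y)=\max_x\phi_i(x,y)$, we assume that
\begin{equation}\label{eq:setting}
 \E_y\phi_i(x,y)=1\quad(x\in X),\qquad
 \|\beta_i\|_{2s}\le\e^{\ell^3},\qquad
 \frac1{rt\ell^3}\le h_i\le\frac\ell t.
\end{equation}
One may think of $\phi_i(x,\cdot)$ as the normalised indicator of the colour-$i$
neighbourhood of $x$ in a page set.

For a probability measure $\nu$ on $X$ and a tuple $T=(x_1,\ldots,x_n)\in X^n$,
define
\[
 \phi_i(\nu)=\sum_x\nu(x)\phi_i(x,\cdot),\qquad
 w_i(T)=\E_y\prod_{a=1}^n\phi_i(x_a,y),\qquad
 Z_i(x,x')=w_i(x,x')-1.
\]
Thus $\E_{\nu^n}w_i=\|\phi_i(\nu)\|_n^n$. The \emph{gain} of a nonempty set
$X'\subseteq X$ in colour $i$ is
\[
 g_i(X')=\min_\nu\log\|\phi_i(\nu)\|_{2s}\ge0,
\]
where $\nu$ ranges over the probability measures supported on $X'$. We call $X$
\emph{stable} if every nonempty $X'\subseteq X$ satisfies
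\begin{equation}\label{eq:stable}
 \log\frac1{\mu(X')}\ge\frac r{\ell^2}\sum_{i\in I}
 \min\left\{t,\frac{g_i(X')}{h_i}\right\}.
\end{equation}
Probabilities involving the $Z_i$ refer to a pair $(x,x')$ with law $\mu^2$.

\begin{theorem}\label{thm:corr}
There is an absolute constant $C_1\ge1$ such that, if $X$ is stable, then
\[
 \Pp\bigl(Z_i\ge-h_i\text{ for all }i\in I\bigr)\ge\exp(-C_1r\ell\log^2\ell).
\]
\end{theorem}

The main work is to bound the joint upper tail of the $Z_i$. We begin with three
lemmas that do not use stability. The first passes from a single measure with
large norm to a set with large gain.

\begin{lemma}\label{lem:level}
For every $i\in I$ and every probability measure $\nu$ on $X$, there is a function
$f\colon X\to[0,\e^{\ell^3}]$ with $\E_\nu f=\|\phi_i(\nu)\|_{2s}$ such that, for
every real $v$, each nonempty $X'\subseteq\{f\ge\e^v\}$ has $g_i(X')\ge v$.
\end{lemma}

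\begin{proof}
Let $\rho=(\phi_i(\nu)/\|\phi_i(\nu)\|_{2s})^{2s-1}$ and
$f(x)=\E_y\phi_i(x,y)\rho(y)$. By H\"older's inequality, every probability
measure $\nu'$ satisfies
$\E_{\nu'}f\le\|\phi_i(\nu')\|_{2s}\le\|\beta_i\|_{2s}$. The first inequality is
an equality for $\nu'=\nu$. All the assertions follow.
\end{proof}

The second is a weighted form of dependent random choice.

\begin{lemma}\label{lem:drc}
Let $\nu$ be a probability measure on $X$, let $1\le n\le2s$, and let
$w=w_{i_1}\cdots w_{i_N}$, viewed as a function on $X^n$. Here $N\ge0$ and
repeated indices are allowed. Then $\E_{\nu^n}w\ge1$. Moreover, there are a random
probability measure $\nu'$ on $X$ and a random number $D$ such that
\[
 \nu'\le D\nu,\qquad \E D^n\le\e^{\ell^3nN},
\]
and the average of $(\nu')^n$ is the probability measure proportional to
$w\,\nu^n$.
\end{lemma}

\begin{proof}
For $\yy\in Y_{i_1}\times\cdots\times Y_{i_N}$, put
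$\phi_\yy(x)=\prod_a\phi_{i_a}(x,y_a)$ and $z_\yy=\E_\nu\phi_\yy$. Under the
product measure, $\E_\yy z_\yy=1$, so $z:=\E_{\nu^n}w=\E_\yy z_\yy^n\ge1$. Now
choose $\yy$ with density $z_\yy^n/z$ with respect to the product measure, and
set $\nu'=\phi_\yy\nu/z_\yy$ and $D=\prod_a\beta_{i_a}(y_a)/z_\yy$. The average of
$(\nu')^n$ is $w\,\nu^n/z$, and $\E D^n\le z^{-1}\prod_a\|\beta_{i_a}\|_n^n$.
\end{proof}

The third amplifies a correlation between pairs. The essential feature of
alternative (b) is that the exponent is quadratic in $s$.

\begin{lemma}\label{lem:amplify}
Let $S\subseteq I$, $w=\prod_{i\in S}w_i$, $A\ge1$ and $U>0$. Suppose that
$\Pp(w(x,x')\ge\e^U)\ge\e^{-A}$. Then at least one of the following holds.
\begin{itemize}
\item[\textup{(a)}] Some probability measure $\nu\le2\e^A\mu$ satisfies
$\E_{\nu^s}w>\e^{sU/2}$.
\item[\textup{(b)}] $\E_{\mu^{2s}}w^m\ge\e^{ms^2U/4}$ for every integer
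$m\ge s+16A/U$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\yy\in\prod_{i\in S}Y_i$, write $\phi(x,\yy)=\prod_{i\in S}\phi_i(x,y_i)$ and
$\phi(T,\yy)=\prod_{x\in T}\phi(x,\yy)$. Then $w(T)=\E_\yy\phi(T,\yy)$. Put
\[
 J(x)=\{x':w(x,x')\ge\e^U\},\qquad X_0=\{x:\mu(J(x))\ge\e^{-A}/2\},
\]
so that $\mu(X_0)\ge\e^{-A}/2$. Choose $x$ uniformly from $X_0$, and then $T$
uniformly from $J(x)^s$. The pair $(x,T)$ has density at most
$K=(2\e^A)^{s+1}$ with respect to $\mu^{s+1}$.

Assume that (a) fails. Then $\E w(T)\le\e^{sU/2}$. For fixed $x$, Jensen's
inequality for the probability density $\phi(x,\cdot)$ gives
\[
 \E_Tw(T,x)=\E_\yy\phi(x,\yy)\bigl(\E_{x'\in J(x)}\phi(x',\yy)\bigr)^s
 \ge\bigl(\E_{x'\in J(x)}w(x,x')\bigr)^s\ge\e^{sU}.
\]
Given $T$, draw $x_1,\ldots,x_s$ independently from the conditional law of $x$.
A second application of Jensen's inequality, now with weight $\phi(T,\yy)$, gives
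\begin{equation}\label{eq:amp}
 \E w(T,x_1,\ldots,x_s)
 =\E_T\E_\yy\phi(T,\yy)\,\E[\phi(x,\yy)\mid T]^s
 \ge\frac{(\E w(T,x))^s}{(\E w(T))^{s-1}}\ge\e^{s^2U/2}.
\end{equation}

Let $Q$ be the density of $(T,x_1,\ldots,x_s)$ with respect to $\mu^{2s}$, and let
$Q_0$ be the density of $T$ with respect to $\mu^s$. On the support of $Q$ we
have $Q\le K^sQ_0^{1-s}$. Put $\varepsilon=1/(m-1)$. Since $m>s$, the exponent
$1-(s-1)\varepsilon$ lies in $(0,1]$, so
\[
 \E_{\mu^{2s}}Q^{1+\varepsilon}
 \le K^{s\varepsilon}\,\E_{\mu^s}Q_0^{1-(s-1)\varepsilon}\le K^{s\varepsilon}.
\]
By H\"older's inequality, the left-hand side of \eqref{eq:amp} is at most
$(K^s\,\E_{\mu^{2s}}w^m)^{1/m}$. Finally, $\log K^s\le4s^2A\le ms^2U/4$, which
gives (b).
\end{proof}

We can now prove the tail bound.

\begin{lemma}\label{lem:tail}
If $X$ is stable, then for every $u\ge\ell^{30}$ and every $S_0\subseteq I$,
\[
 \Pp\bigl(Z_i\ge uh_i\text{ for all }i\in S_0\bigr)
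 \le\exp\bigl(-|S_0|\,\ell^2\log^3u\bigr).
\]
\end{lemma}

\begin{proof}
Suppose that this fails, so in particular $S_0\ne\emptyset$. The range of the
$h_i$ in \eqref{eq:setting} is covered by at most $2\ell$ intervals whose
endpoints have ratio $3$. Hence there is $S\subseteq S_0$ with
$|S|\ge|S_0|/(2\ell)$ such that $h=\min_{i\in S}h_i$ satisfies $h_i\le3h$ for all
$i\in S$. Put
\[
 \alpha=2\ell^3\log^3u,\qquad \kappa=\tfrac12\min\{uh,1\}.
\]
Since $1+uh\ge\e^\kappa$, Lemma~\ref{lem:amplify} applies with $A=\alpha|S|$ and
$U=\kappa|S|$.

We record some estimates. Some pair has
$uh\le Z_i\le\|\beta_i\|_2^2\le\e^{2\ell^3}$, so $\log u\le3\ell^3+\log t$ and
$\alpha\le\ell^{13}+\ell^4\log^3t$. Together with $u,rt\ge\ell^{30}$, this gives
\begin{equation}\label{eq:alpha}
 \alpha\le\frac u{\ell^{20}},\qquad \alpha\le\frac{rt}{\ell^{15}},\qquad
 \text{and}\qquad \alpha\le\frac t{\ell^5}\ \text{ if }t\ge\ell^{20}.
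\end{equation}
By \eqref{eq:setting} and the definition of $s$,
\begin{equation}\label{eq:kappa}
 \frac\kappa h\ge\frac12\min\left\{u,\frac t\ell\right\},\qquad
 s\kappa\ge sh\ge\frac1{r\ell^{23}}\ge\e^{-2\ell}.
\end{equation}

\medskip\noindent\emph{Case \textup{(a)}.}
Here $s\ge2$, since $w=1$ on $1$-tuples, and so $t>\ell^{20}$. Multiply the
functions $w_i$, $i\in S$, together one at a time. At some point the expectation
under $\nu^s$ increases by a factor of at least $\e^{s\kappa/2}$. Thus there are
$j\in S$ and a product $\tilde w$ of fewer than $r$ of the $w_i$ with
$\E_{\nu^s}w_j\tilde w\ge\e^{s\kappa/2}\,\E_{\nu^s}\tilde w$. Apply
Lemma~\ref{lem:drc} to $\tilde w$ with $n=s$. The resulting random measure
satisfies
\[
 \E\|\phi_j(\nu')\|_s^s\ge\e^{s\kappa/2}.
\]
The event $D>\e^{3\ell^3r}$ has probability at most $\e^{-2\ell^3rs}$, and always
$\|\phi_j(\nu')\|_s^s\le\e^{\ell^3s}$. So this event contributes at most
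$\e^{-\ell^3}\le s\kappa/4$ to the expectation. As
$\e^{s\kappa/2}-s\kappa/4\ge\e^{s\kappa/4}$, we may fix an outcome with
\begin{equation}\label{eq:casea}
 \nu'\le2\e^{A+3\ell^3r}\mu\le\e^{2r\alpha}\mu,\qquad
 \|\phi_j(\nu')\|_{2s}\ge\|\phi_j(\nu')\|_s\ge\e^{\kappa/4}.
\end{equation}

Let $f$ be given by Lemma~\ref{lem:level} for $j$ and $\nu'$. By stability,
\[
 \mu(f\ge\e^v)\le\e^{-\Gamma(v)}\quad(v\ge0),\qquad\text{where }
 \Gamma(v)=\frac r{\ell^2}\min\left\{t,\frac v{3h}\right\}.
\]
For $v\ge\kappa/8$, the bounds \eqref{eq:alpha} and \eqref{eq:kappa} give
$\Gamma(v)\ge r\min\{u,t\}/(48\ell^3)\ge4r\alpha$, and hence
$\nu'(f\ge\e^v)\le\e^{-\Gamma(v)/2}$. Since $r/(6\ell^2h)\ge2$, we obtain
\[
 \E_{\nu'}f-\e^{\kappa/8}
 \le\int_0^{\ell^3}\e^{v-\Gamma(v)/2}\,dv
 \le\frac{12\ell^2h}r+\exp\!\left(\ell^3-\frac{rt}{2\ell^2}\right)
 \le7\ell^2h<\frac\kappa8.
\]
The last step uses \eqref{eq:kappa} and $t>\ell^{20}$. Therefore
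$\E_{\nu'}f<\e^{\kappa/4}$, contradicting \eqref{eq:casea}.

\medskip\noindent\emph{Case \textup{(b)}.}
Put $m=s+\lceil16\alpha/\kappa\rceil$ and $\gamma=s^2\kappa/4$. By
\eqref{eq:alpha} and \eqref{eq:setting},
\begin{equation}\label{eq:m}
 m\le s+1+\frac{32\alpha}{uh}+32\alpha\le\frac{rt}{\ell^{14}}.
\end{equation}
For $S'\subseteq S$, let
$\Phi(S')=\E_{\mu^{2s}}\prod_{i\in S'}(\e^{-\gamma}w_i)^m$. Then
$\Phi(S)\ge1=\Phi(\emptyset)$, so $\Phi$ attains its maximum at a nonempty set
$S_1$. Let $Q$ be the probability measure proportional to
$\prod_{i\in S_1}w_i^m\cdot\mu^{2s}$. On the support of $Q$, define
\[
 \Theta=\prod_{i\in S_1}\bigl(1+(\e^\gamma/w_i)^m\bigr).
\]
Expanding the product and using the choice of $S_1$, we find that
\[
 \E_Q\Theta\le\sum_{S'\subseteq S_1}\frac{\Phi(S_1\setminus S')}{\Phi(S_1)}
 \le2^{|S_1|}.
\]
By Lemma~\ref{lem:drc} with $n=2s$ and $N=m|S_1|$, and two applications of
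Markov's inequality, there is a probability measure $\nu_0$ such that
$\nu_0^{2s}$ is supported within the support of $Q$ and
\begin{equation}\label{eq:nu0}
 \nu_0\le3\e^{\ell^3m|S_1|}\mu,\qquad \E_{\nu_0^{2s}}\Theta\le3\cdot2^{|S_1|}.
\end{equation}

Suppose that $\nu$ is obtained by conditioning $\nu_0$ on a set of
$\nu_0$-measure at least $\e^{-2\ell^3|S_1|}$. We claim that
\begin{equation}\label{eq:half}
 \|\phi_i(\nu)\|_{2s}\ge\e^{s\kappa/16}\quad
 \text{for more than half of the colours }i\in S_1.
\end{equation}
Indeed, Jensen's inequality and \eqref{eq:nu0} give
\[
 \E_{\nu^{2s}}\log\Theta\le\log(3\cdot2^{|S_1|})+4s\ell^3|S_1|\le5s\ell^3|S_1|.
\]
Every colour makes a nonnegative contribution to $\log\Theta$. A colour that
violates the inequality in \eqref{eq:half} has $\E_{\nu^{2s}}w_i<\e^{\gamma/2}$,
so its expected contribution is at least
\[
 m\bigl(\gamma-\log\E_{\nu^{2s}}w_i\bigr)>\frac{m\gamma}2\ge2s^2\alpha>10s\ell^3.
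\]
This proves the claim.

We now treat the colours one at a time, starting from $\nu=\nu_0$. While fewer
than half of the colours in $S_1$ have been treated, choose an untreated colour
$i$ that satisfies the inequality in \eqref{eq:half}. Take $f$ from
Lemma~\ref{lem:level}, and condition $\nu$ on $\{f\ge\e^{s\kappa/32}\}$. By
\eqref{eq:kappa}, this set has $\nu$-measure at least
\[
 \bigl(\e^{s\kappa/16}-\e^{s\kappa/32}\bigr)\e^{-\ell^3}
 \ge\frac{s\kappa}{32}\e^{-\ell^3}\ge\e^{-2\ell^3},
\]
so \eqref{eq:half} remains available throughout. Let $X'$ be the intersection of
the sets used. Then $\nu_0(X')\ge\e^{-2\ell^3|S_1|}$, and hence
$\mu(X')\ge\e^{-4\ell^3m|S_1|}$. Also $g_i(X')\ge s\kappa/32$ for at least half of
the colours in $S_1$.

Since $su\ge t$, the first bound in \eqref{eq:kappa} gives
$s\kappa/h\ge t/(2\ell)$. Stability therefore implies that
\[
 4\ell^3m\ge\frac r{2\ell^2}\min\left\{t,\frac{s\kappa}{96h}\right\}
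 \ge\frac{rt}{384\,\ell^3},
\]
which contradicts \eqref{eq:m}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
We may assume that $I\ne\emptyset$. Put $z_i=Z_i/h_i$, and let $\mathcal E$ be the
event that $z_i\ge-1$ for all $i\in I$. We have
$z_i=\langle\sigma_i(x),\sigma_i(x')\rangle$, where
$\sigma_i(x)=(\phi_i(x,\cdot)-1)/\sqrt{h_i}\in L^2(Y_i)$. As observed in
\cite{BBC}, all mixed moments are therefore nonnegative:
\[
 \E\prod_iz_i^{a_i}
 =\Bigl\|\E_x\bigotimes_i\sigma_i(x)^{\otimes a_i}\Bigr\|^2\ge0.
\]

Let $n=\lceil\ell\rceil$ and define
\[
 \Pi(z)=\prod_{a=0}^\infty(1+2^{-a}z)^{2n},\qquad F(z)=1+\Pi(z),\qquad
 G(z)=F(z)-F(-z).
\]
These are entire functions with nonnegative Taylor coefficients. On the real line
$F\ge1$ and $G/F\le1$. If $y\ge1$, then $2^{-a}y\in[1,2)$ for some $a\ge0$, and so
$\Pi(-y)\le9^{-n}\Pi(y)$. Also $\Pi(y)\ge4^n$. Hence
$F(-y)\le2\cdot4^{-n}F(y)$, and
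\[
 \frac{G(-y)}{F(-y)}\le1-\frac{4^n}2\le-r.
\]
It follows that
\[
 \sum_{j\in I}G(z_j)\prod_{i\ne j}F(z_i)
 =\prod_{i\in I}F(z_i)\cdot\sum_{j\in I}\frac{G(z_j)}{F(z_j)}
\]
is at most $-1$ off $\mathcal E$, and is at most $r\prod_iF(z_i)$ on $\mathcal E$.
Its expectation is nonnegative, because its Taylor coefficients are. Thus
\begin{equation}\label{eq:master}
 1-\Pp(\mathcal E)\le r\,\E\Bigl[\one_{\mathcal E}\prod_{i\in I}F(z_i)\Bigr].
\end{equation}

If $|z|\le y$ and $y\ge2$, then splitting the product at $2^a=y$ gives
\begin{equation}\label{eq:growth}
 \log F(z)\le\log2+2n\bigl((1+\log_2y)\log(2y)+2\bigr)\le C\ell\log^2y
\end{equation}
for an absolute constant $C$. For $a\ge0$, put $u_a=\ell^{30\cdot2^a}$ and
$N_a=|\{i\in I:z_i\ge u_a\}|$. Since $u_{a+1}=u_a^2$, on $\mathcal E$ we have
\[
 \sum_i\log F(z_i)\le Cr\ell\log^2u_0+\Sigma,\qquad\text{where }
 \Sigma=4C\ell\sum_{a\ge0}N_a\log^2u_a.
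\]
Summing Lemma~\ref{lem:tail} over all $S_0\subseteq I$ gives
$\E\exp(N_a\ell^2\log^3u_a)\le2^r$. As $2^{a+4}C\le\ell\log u_a$, convexity yields
\[
 \E\e^{2\Sigma}\le\sum_{a\ge0}2^{-a-1}\,
 \E\exp\bigl(2^{a+4}C\ell N_a\log^2u_a\bigr)\le2^r.
\]
By \eqref{eq:master} and the Cauchy--Schwarz inequality,
\[
 1-\Pp(\mathcal E)\le r\,2^{r/2}\exp(900Cr\ell\log^2\ell)\,\Pp(\mathcal E)^{1/2},
\]
and the theorem follows.
\end{proof}

\section{The book lemma}\label{sec:book}
We work in an $r$-coloured complete graph. For a colour $i$, vertex sets
$X\ne\emptyset$ and $Y$, which may overlap, and a positive integer $n$, define
\[
 \Lambda_i(X,Y,n)=\min_\nu\sum_{y\in Y}\nu(N_i(y))^n,
\]
where $\nu$ ranges over the probability measures on $X$. This quantity is at most
$|Y|$, and does not decrease when $X$ shrinks. If every $x\in X$ has
$|N_i(x)\cap Y|\ge p|Y|$, then $\Lambda_i(X,Y,n)\ge p^n|Y|$ by convexity. For
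nonempty $Y$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:double}
 \Lambda_i(X,Y,2n)\ge\Lambda_i(X,Y,n)^2/|Y|.
\end{equation}
A minimising measure supplies the functions needed in Section~\ref{sec:corr}.

\begin{lemma}\label{lem:dual}
Let $n\ge2$, and suppose that $\Lambda=\Lambda_i(X,Y,n)>0$. There are a
probability measure on $Y$ and a function $\phi\colon X\times Y\to[0,\infty)$ with
\[
 \E_y\phi(x,y)=1\quad(x\in X),\qquad \E_y\max_x\phi(x,y)^n\le|Y|/\Lambda,
\]
such that the following hold for every nonempty $X'\subseteq X$.
\begin{itemize}
\item[\textup{(i)}] $\Lambda_i(X',Y,n)\ge\Lambda\min_\nu\|\phi(\nu)\|_n^n$, where
$\nu$ ranges over the probability measures on $X'$.
\item[\textup{(ii)}] If $x\in X$, $0\le h\le1$ and
$\E_y\phi(x,y)\phi(x',y)\ge1-h$ for all $x'\in X'$, then
\[
 \Lambda_i(X',Y\cap N_i(x),n-1)\ge(1-h)^{n-1}\Lambda.
\]
\end{itemize}
\end{lemma}

\begin{proof}
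Let $\nu_*$ attain the minimum, put $d(y)=\nu_*(N_i(y))$, and give $y$ probability
$d(y)^n/\Lambda$. Differentiating at $\nu_*$ towards the point mass at $x$ shows
that $\sum_{y\in Y\cap N_i(x)}d(y)^{n-1}\ge\Lambda$ for every $x\in X$. Let
$\theta(x)\in(0,1]$ be the ratio of the right-hand side to the left-hand side.
Set $\phi(x,y)=\theta(x)/d(y)$ if $y\in N_i(x)$ and $d(y)>0$, and $\phi(x,y)=0$
otherwise. The first two assertions are immediate.

Every probability measure $\nu$ on $X$ satisfies
$\nu(N_i(y))\ge d(y)\phi(\nu)(y)$, which gives (i). If $\nu$ is supported on $X'$,
then
\[
 \sum_{y\in Y\cap N_i(x)}\nu(N_i(y))^{n-1}
 \ge\Lambda\,\E_y\phi(x,y)\phi(\nu)(y)^{n-1}
 \ge\Lambda\bigl(\E_y\phi(x,y)\phi(\nu)(y)\bigr)^{n-1}
\]
by Jensen's inequality. This gives (ii).
\end{proof}

\begin{theorem}\label{thm:book}
Assume \eqref{eq:params}, and put $C_2=40C_1$ and $\delta=1/(rt\ell^2)$. Let
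$I\subseteq[r]$, and let $t_1,\ldots,t_r\ge t$ be integers with
$\sum_it_i\le6rt$. Let $X_0$ and $W_i$ $(i\in I)$ be nonempty vertex sets, and let
$p_i\ge\e^{-\ell}$ $(i\in I)$. Suppose that
\[
 |X_0|\ge\exp(C_2r^2t\ell\log^2\ell),\qquad
 |N_i(x)\cap W_i|\ge p_i|W_i|\quad(x\in X_0,\ i\in I).
\]
Then either there is a colour-$i$ clique of size $t_i$ for some $i\notin I$, or
there is a colour-$i$ book $(T,P)$ for some $i\in I$ with
\[
 t_i\le|T|\le2t_i,\qquad P\subseteq W_i,\qquad
 |P|\ge\e^{-\delta t_i^2}p_i^{|T|}|W_i|.
\]
\end{theorem}

\begin{proof}
We maintain a reservoir $X$ and colour-$i$ cliques $T_i$ $(i\in[r])$, with $T_i$
joined to all of $X$ in colour $i$. For $i\in I$ we also maintain the page set
$Y_i=W_i\cap\bigcap_{v\in T_i}N_i(v)$ and an integer $n_i\ge\tau_i$, where
$\tau_i=\lfloor t_i/(4\ell)\rfloor$. By \eqref{eq:params},
$\tau_i\ge t_i/(5\ell)\ge2s$. Initially $X=X_0$, the cliques are empty, and
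$n_i=t_i+\tau_i$. For $i\in I$ define
\[
 V_i=\delta t_i^2+\log\frac{\Lambda_i(X,Y_i,n_i)}{p_i^{|T_i|+n_i}|W_i|},\qquad
 h_i=\frac{V_i}{16t_i^2},
\]
and put
\[
 \Psi=\log|X|+r\sum_{i\in I}t_i\log V_i,\qquad
 \varepsilon=\exp(-C_1r\ell\log^2\ell).
\]
Initially $V_i\ge\delta t_i^2$. Note that $\delta t_i\le1$, since $t_i\le6rt$, and
that shrinking $X$ cannot decrease $V_i$. We shall check that at the start of
every round
\begin{equation}\label{eq:invariant}
 |T_i|+n_i\le2t_i,\qquad \tfrac12\delta t_i^2\le V_i\quad(i\in I),
 \qquad \varepsilon|X|\ge2.
\end{equation}
Since $\Lambda_i(X,Y_i,n_i)\le|W_i|$, we also have
\begin{equation}\label{eq:Vupper}
 V_i\le4\ell t_i\quad\text{whenever }|T_i|+n_i\le3t_i.
\end{equation}
Each round has three parts.

\medskip\noindent\emph{Stabilisation.}
Replace $X$ by a nonempty subset that maximises $\Psi$. For each $i\in I$, apply
Lemma~\ref{lem:dual} to $(X,Y_i,n_i)$ to obtain $\phi_i$. By \eqref{eq:invariant}
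and \eqref{eq:Vupper}, we have $\delta/32\le h_i\le\ell/(4t)$. Since $V_i>0$, we
have $|Y_i|/\Lambda_i(X,Y_i,n_i)\le\e^{3\ell t_i}$, and so
\[
 \|\beta_i\|_{2s}\le\|\beta_i\|_{n_i}\le\e^{3\ell t_i/\tau_i}\le\e^{15\ell^2}.
\]
Thus \eqref{eq:setting} holds. By Lemma~\ref{lem:dual}(i), passing to a nonempty
$X'\subseteq X$ would increase $V_i$ by at least $n_ig_i(X')$. The maximality of
$\Psi$ and the inequality $\log(1+x)\ge\frac12\min\{1,x\}$ give
\[
 \log\frac{|X|}{|X'|}
 \ge r\sum_{i\in I}t_i\log\left(1+\frac{n_ig_i(X')}{V_i}\right)
 \ge\frac r2\sum_{i\in I}\min\left\{t,\frac{g_i(X')}{80\ell h_i}\right\}.
\]
Hence $X$ is stable.

\medskip\noindent\emph{Extension.}
By Theorem~\ref{thm:corr}, there are $x\in X$ and $X'\subseteq X$ with
$|X'|\ge\varepsilon|X|$ such that $Z_i(x,x')\ge-h_i$ for all $x'\in X'$ and
$i\in I$. We show below that $\varepsilon|X|\ge2$ still holds at this point, so
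some colour $j\in[r]$ has $|X'\cap N_j(x)|\ge\varepsilon|X|/(2r)$. Add $x$ to
$T_j$ and replace $X$ by $X'\cap N_j(x)$. If $j\in I$, also replace $Y_j$ by
$Y_j\cap N_j(x)$ and $n_j$ by $n_j-1$.

For $j\in I$ this leaves $|T_j|+n_j$ unchanged, and by Lemma~\ref{lem:dual}(ii) it
decreases $V_j$ by at most $2h_jn_j\le V_j/(4t_j)$. No other $V_i$ decreases.
Therefore $\Psi$ decreases by at most
$\log(2r/\varepsilon)+r/2\le2\log(1/\varepsilon)$.

\medskip\noindent\emph{Stopping and renewal.}
If $j\notin I$ and $|T_j|=t_j$, stop. If $j\in I$ and $n_j=\tau_j$, then
$|T_j|\ge t_j$, because $|T_j|+n_j$ never falls below its initial value. In this
case stop if
\[
 |Y_j|\ge\e^{-\delta t_j^2}p_j^{|T_j|}|W_j|,
\]
since $(T_j,Y_j)$ is then the required book. If this inequality fails,
\emph{renew} colour $j$ by replacing $n_j$ with $2\tau_j$. By \eqref{eq:double},
the new value of $V_j$ is at least
\[
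 \delta t_j^2+2(V_j-\delta t_j^2)+\log\frac{p_j^{|T_j|}|W_j|}{|Y_j|}\ge2V_j.
\]

\medskip
It remains to verify \eqref{eq:invariant}, by induction on the number of rounds.
After $a$ renewals of colour $i$ and at most $2t_i$ extensions in that colour,
\[
 |T_i|+n_i=t_i+(a+1)\tau_i,\qquad
 V_i\ge2^a\left(1-\frac1{4t_i}\right)^{2t_i}\delta t_i^2\ge2^{a-1}\delta t_i^2.
\]
Just after a renewal we have $|T_i|+n_i\le2t_i+\tau_i\le3t_i$, so
\eqref{eq:Vupper} gives $2^a\le8\ell/(\delta t_i)\le8r\ell^3$. Hence $a\le2\ell$,
and in fact $|T_i|+n_i\le t_i+(2\ell+1)\tau_i\le2t_i$. This proves the first two
assertions of \eqref{eq:invariant}, and shows that there are at most
$2\sum_it_i\le12rt$ rounds.

Only extensions can decrease $\Psi$. Comparing its current and initial values,
and using \eqref{eq:Vupper}, we see that at all times
\begin{align*}
 \log|X|&\ge\log|X_0|-r\sum_{i\in I}t_i\log\frac{4\ell}{\delta t_i}
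 -24rt\log\frac1\varepsilon\\
 &\ge\log|X_0|-36rt\log\frac1\varepsilon\ \ge\ \log\frac2\varepsilon,
\end{align*}
since $\log|X_0|\ge40rt\log(1/\varepsilon)$. So every round can be carried out,
and the process stops with one of the two stated outcomes.
\end{proof}

\section{Proof of the Ramsey bounds}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:offdiag}]
Increase $\ell_0$ if necessary, in terms of $C_2$, and then choose $C$
sufficiently large. Fix $r\ge2$ and an integer $M\ge CrL_r^2\log(8r)$, and put
\[
 \ell=\max\{\ell_0,4\log r\},\qquad
 t=\left\lfloor\frac{M\log r}{5C_2r\ell\log^2\ell}\right\rfloor,\qquad
 \eta=\frac t{48M}.
\]
Up to absolute constant factors, $\ell$ equals $\log(8r)$ and $t$ equals
$M/(rL_r^2)$. So \eqref{eq:params} holds by the choice of $C$. Also $t\le M$, and
by the choice of $\ell_0$,
\begin{equation}\label{eq:choices}
 \delta=\frac1{rt\ell^2}\le\frac1{48M},\qquad \frac t{2rM}\ge\e^{-\ell}.
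\end{equation}

Keeping $M$ fixed, put $B_0=(r+1)M/2$. We prove by induction on $B$ that every
$\bb\in\{1,\ldots,M\}^r$ satisfies
\begin{equation}\label{eq:induction}
 R(\bb+\one)\le\mathcal U(\bb):=\frac2{r!}\M(\bb)\,\e^{-\eta(B-B_0)_+}.
\end{equation}
This suffices: when $\max_ib_i=M$ we have $\eta(B-B_0)_+=\eta r\psi(\bb)/2$, and
$\eta r$ is at least an absolute constant times $1/L_r^2$.

If $B\le B_0$, then \eqref{eq:induction} is Lemma~\ref{lem:base}. Suppose that
$B>B_0$, so that $q_i=b_i/B\le2/3$ for all $i$. If \eqref{eq:induction} fails,
there is an $r$-coloured complete graph on a set $W$, with
$|W|+1>\mathcal U(\bb)$, that has no colour-$i$ $K_{b_i+1}$ for any $i$. We have
\[
 H(\bb)\ge B\log\frac BM\ge\frac{rM}2\log\frac{r+1}2\ge\frac{rM\log r}4.
\]
Since $\eta\le1/48$ and $M$ is large, \eqref{eq:entropy} gives
\begin{equation}\label{eq:size}
 8^{-r}|W|\ge\exp\!\left(\frac{rM\log r}5\right)\ge\exp(C_2r^2t\ell\log^2\ell).
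\end{equation}

We claim that every colour-$i$ book $(T,P)$ in $W$ with $n=|T|\ge1$ satisfies
\begin{equation}\label{eq:pages}
 |P|<\theta|W|,\qquad\text{where }
 \theta=q_i^n\exp\!\left(\eta n-\frac{n(n-1)}{6b_i}\right).
\end{equation}
We may assume that $P$ is nonempty, so $n<b_i$. Then $P$ has no colour-$i$
$K_{b_i-n+1}$. The induction hypothesis and Lemma~\ref{lem:curv} give
\[
 |P|+1\le\mathcal U(\bb-n\ee_i)\le\theta\,\mathcal U(\bb)<\theta(|W|+1),
\]
and \eqref{eq:pages} follows because $\theta\le1$.

The case $n=1$ of \eqref{eq:pages} allows us to apply Lemma~\ref{lem:profile}; its
condition $|W|\ge4/\eta$ follows from \eqref{eq:size}. Let $X$ and
$z_1,\ldots,z_r$ be as in that lemma, and set
\[
 t_i=t+\lceil48Bz_i\rceil,\qquad I=\{i:t_i\le b_i\},\qquad p_i=q_i-z_i.
\]
Then $\sum_it_i\le rt+r+192B\eta\le6rt$. For $i\in I$ we have
$z_i/q_i\le t_i/(48b_i)\le1/48$, and therefore
\[
 p_i\ge q_i\exp\!\left(-\frac{t_i}{24b_i}\right)\ge\frac{q_i}2
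 \ge\frac t{2rM}\ge\e^{-\ell}.
\]
By \eqref{eq:size}, we may apply Theorem~\ref{thm:book} with $X_0=X$ and $W_i=W$.
Its first outcome is impossible, since $t_i>b_i$ for $i\notin I$. So for some
$i\in I$ there is a colour-$i$ book $(T,P)$ with $n=|T|\ge t_i$ and, by
\eqref{eq:choices},
\[
 \frac{|P|}{|W|}\ge q_i^n\exp\!\left(-\frac{nt_i}{24b_i}-\delta t_i^2\right)
 \ge q_i^n\exp\!\left(-\frac{n^2}{16b_i}\right).
\]
On the other hand, $\eta\le n/(48b_i)$ and $n-1\ge n/2$, so
\[
 \eta n-\frac{n(n-1)}{6b_i}\le\frac{n^2}{48b_i}-\frac{n^2}{12b_i}
 =-\frac{n^2}{16b_i}.
\]
This contradicts \eqref{eq:pages} and proves \eqref{eq:induction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\bb=(k-1,\ldots,k-1)$. Then $\M(\bb)\le r^{r(k-1)}$ and $\psi(\bb)\ge k/4$.
If $k-1\ge CrL_r^2\log(8r)$, the result follows from Theorem~\ref{thm:offdiag}.
Otherwise $k\le8CrL_r^2\log r$, and Lemma~\ref{lem:base} already gives
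\[
 R_r(k)\le r^{rk}\e^{-r\log r}\le r^{rk}\exp\!\left(-\frac k{8CL_r^2}\right).
 \qedhere
\]
\end{proof}

We finish with the asymptotic form of Theorem~\ref{thm:offdiag}. The formulas for
$H$ and $\psi$ make sense for all positive real vectors.

\begin{corollary}\label{cor:offdiag}
There is an absolute constant $c>0$ such that, for every $r\ge2$ and every vector
$\mathbf a=(a_1,\ldots,a_r)$ of positive reals,
\[
 \limsup_{n\to\infty}\frac1n\log R(\lceil a_1n\rceil,\ldots,\lceil a_rn\rceil)
 \le H(\mathbf a)-c\,\frac{\psi(\mathbf a)}{L_r^2}.
\]
Moreover, $\psi(\mathbf a)\ge\frac12(2\min_ia_i-\max_ia_i)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:offdiag} and \eqref{eq:entropy} with
$b_i=\lceil a_in\rceil-1$. Both $H$ and $\psi$ are continuous and homogeneous of
degree one, so the first assertion follows. For the second, use
$\sum_ia_i\ge\max_ia_i+(r-1)\min_ia_i$.
\end{proof}

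The factor $L_r^2$ enters only through the growth bound \eqref{eq:growth} on the
range $y\le\ell^{30}$, where Lemma~\ref{lem:tail} gives no information. If
Theorem~\ref{thm:corr} held with $\exp(-O(r\ell))$ on the right, the same argument
would give $R_r(k)\le\e^{-ck}r^{rk}$. We do not know whether it does.

\section*{AI Usage Disclosure}
The proofs and the text of this paper were produced by Claude, an AI system made
by Anthropic.

\end{document}
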